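\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\li}{\operatorname{li}}

\begin{document}

\title[Primitive polynomials modulo primes]{On integer polynomials which are primitive modulo infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

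\subjclass[2020]{11A07, 11B37, 11N36, 11R45}
\keywords{Artin's conjecture, inert primes, primitive polynomials, units}

\begin{abstract}
We show unconditionally that, for every $n$, almost all monic integer polynomials of degree $n$ are primitive modulo infinitely many primes $p$, that is, have a root which generates $\F_{p^n}^*$. More precisely, we prove an analogue for prime ideals of arbitrary residue degree of the theorems of Gupta and Murty and of Heath-Brown on Artin's conjecture. We also show that in all but finitely many $S_n$-fields of degree $n$, every unit of infinite order has order $\gg p^{n-1}$ modulo infinitely many inert primes $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up}
A monic polynomial of degree $n$ over $\F_p$ is \emph{primitive} if it is irreducible and its roots generate $\F_{p^n}^*$. Given a monic $f\in\Z[X]$, we ask whether $f$ is primitive modulo infinitely many primes. If $\alpha$ is a root of an irreducible $f$, this asks whether $\alpha$ is a primitive root modulo infinitely many rational primes that are inert in $\Q(\alpha)$.

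For $n=1$ this is the qualitative form of Artin's conjecture. Hooley~\cite{Hoo} proved it under the Generalised Riemann Hypothesis (GRH). Gupta and Murty~\cite{GM} showed unconditionally that it holds for at least one member of a suitable finite set of bases, and Heath-Brown~\cite{HB1} that it fails for at most two prime bases. Lenstra~\cite{Len} extended Hooley's theorem to number fields. However, when prime ideals are counted by norm, those of degree greater than one have density zero, so this gives no information on inert primes.

For $n=2$, Roskam~\cite{Ros1,Ros3} obtained density theorems under the GRH. Narkiewicz~\cite{Nar} and Cohen~\cite{Coh1,Coh2} obtained unconditional results in the style of~\cite{GM,HB1}. Kimmel~\cite{Kim} treated some fields of higher degree under the GRH, for primes which split into ideals of degree two. All these arguments use that $p^2-1$ is the product of two factors of size about $p$.

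For $n\ge3$ the problem arises, for example, in the study of prime divisors of linear recurrences~\cite{Ros2}. As far as we know, no polynomial of degree $n\ge 3$ has been shown to be primitive modulo infinitely many primes, even under the GRH, and even the existence of one has been open. The difficulty is that $p^n-1$ may have prime factors much larger than $p$. These are out of reach of the Chebotarev density theorem. They are also out of reach of the usual pigeonhole bound for multiplicative orders, which never gives an order larger than $p$. Here we remove this obstacle for every $n$.

\subsection{Notation}
We write $U\ll V$ or $U=O(V)$ if $|U|\le cV$ for a constant $c$, and $U\asymp V$ if $U\ll V\ll U$. Implied constants may depend on the algebraic numbers and fields under consideration. The named constants introduced from Section~\ref{sec:sets} on depend only on $n$; this is important for the argument.

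The letters $\ell$, $p$, $q$ denote rational primes, $\zeta_k$ is a primitive $k$th root of unity, and $\tau(m)$ is the number of divisors of $m$. For an algebraic number $\alpha$, its norm from $\Q(\alpha)$ to $\Q$ is $\Nm\alpha$. An \emph{$S_n$-field} is a number field of degree $n$ whose Galois closure has group $S_n$.

\subsection{New results}
Our main theorem covers every splitting type. Let $\alpha\neq0$ be an algebraic integer of degree $n$, with minimal polynomial $f$ and splitting field $E$. For a conjugacy class $\cC$ of $\Gal(E/\Q)$, let $N_{\alpha,\cC}(x)$ be the number of primes $p\le x$ such that $p\nmid f(0)\disc f$, the Frobenius class of $p$ is $\cC$, and all irreducible factors of $f$ modulo $p$ are primitive. The last condition says that $\alpha$ is a primitive root modulo every prime ideal of $\Q(\alpha)$ above $p$.

Some hypothesis on $\alpha$ is needed: for instance, $f$ is not primitive modulo any odd prime if $\Nm\alpha$ is a square. We call $q$ a \emph{witness} for $\alpha$ if $q$ divides $\Nm\alpha$ exactly once and is unramified in $\Q(\alpha)$.

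\begin{theorem}\label{thm:main}
For every $n\ge1$ there is a finite set $\cE_n$ of primes with the following property. If an algebraic integer $\alpha$ of degree $n$ has a witness outside $\cE_n$, then for every conjugacy class $\cC$ of $\Gal(E/\Q)$ we have
\begin{equation}\label{eq:artin}
\limsup_{x\to\infty}\frac{(\log x)^{\tau(m)+1}}{x}\,N_{\alpha,\cC}(x)>0,
\end{equation}
where $m$ is the order of the elements of $\cC$.
\end{theorem}

We stress that $\cE_n$ does not depend on the field $\Q(\alpha)$. If $\cC$ consists of $n$-cycles, we conclude that $f$ is primitive modulo infinitely many primes.

For example, let $q$ be an odd prime. The polynomial $X^3-X-q$ is irreducible and has discriminant $4-27q^2$, so $q$ is a witness for its roots. Hence, for all but finitely many $q$, it is primitive modulo infinitely many $p$. Every nonzero integer sequence with $u_{k+3}=u_{k+1}+qu_k$ then has the maximal period $p^3-1$ modulo infinitely many $p$.

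\begin{cor}\label{cor:almost all}
Fix $n\ge1$. Among the monic polynomials in $\Z[X]$ of degree $n$ with coefficients in $[-H,H]$, the proportion of those which are primitive modulo infinitely many primes tends to $1$ as $H\to\infty$.
\end{cor}

Units have no witnesses. Modulo an odd inert prime they lie in the group of elements of $\F_{p^n}^*$ of norm $\pm1$, which has order $2(p^n-1)/(p-1)$. We show that this size is attained up to a constant factor.

\begin{theorem}\label{thm:units}
For every $n\ge2$ there is $c(n)>0$ such that the following holds for all but finitely many $S_n$-fields $K$. Every unit of $K$ of infinite order has multiplicative order at least $c(n)p^{n-1}$ modulo infinitely many primes $p$ which are inert in $K$.
\end{theorem}

\begin{cor}\label{cor:class}
Let $n\ge3$. For all but finitely many $S_n$-fields $K$, there are infinitely many primes $p$ for which the Picard group of the order $\Z+p\cO_K$ has at most $4nh_K/c(n)$ elements, where $h_K$ is the class number of $K$.
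\end{cor}

Both theorems rest on the following estimate.

\begin{theorem}\label{thm:orders}
Let $\alpha_{i,j}$, where $1\le i\le r$ and $1\le j\le d$, be multiplicatively independent algebraic integers in a number field $F$. Let $\Gamma\subseteq(F^*)^d$ be the group generated by the $r$ vectors $(\alpha_{i,1},\ldots,\alpha_{i,d})$. For a prime ideal $\fp$ dividing none of the $\alpha_{i,j}$, let $\Gamma_\fp$ be the reduction of $\Gamma$ modulo $\fp$. Then for $y\ge1$ we have
$$
\sum_{\fp:\ \#\Gamma_\fp\le y}\log \#(\cO_F/\fp)\ll y^{1/d+1/r}.
$$
\end{theorem}

The pigeonhole argument of Matthews~\cite{Mat}, see also~\cite{GM}, gives the exponent $1+1/r$. The gain for $d\geq 2$ is relevant because, for $u\in\F_{p^d}^*$, the vector $(u,u^p,\ldots,u^{p^{d-1}})$ consists of the conjugates of $u$. Thus $r$ algebraic integers with independent conjugates generate a subgroup of $\F_{p^d}^*$ of order at least $p^{dr/(d+r)-\varepsilon}$ for almost all inert $p$. This exponent tends to $d$ as $r$ grows, while the classical exponent $r/(r+1)$ stays below $1$.

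The proof of Theorem~\ref{thm:orders} uses an interpolation determinant, as in Laurent's proof of the six exponentials theorem~\cite{Lau}, together with a zero estimate of Masser~\cite{Mas} and Philippon~\cite{Phi}. We exploit the divisibility of the determinant by many primes, in the manner of the larger sieve of Gallagher~\cite{Gal} and the determinant method of Heath-Brown~\cite{HB2} and Salberger~\cite{Sal}.

The plan of combining a bound for orders with a sieve that removes small prime factors from the group order is due to Gupta and Murty~\cite{GM}. We sieve separately for each $\alpha$ and compare the results inside one common set of primes. This keeps the level of distribution independent of the number of fields involved.

\section{Proof of Theorem~\ref{thm:orders}}

\subsection{Preliminaries}
For $\Sigma\subseteq(\C^*)^d$, let $\Sigma(d)$ be the set of coordinatewise products of $d$ elements of $\Sigma$. We need the following special case of~\cite[Th\'eor\`eme~2.1]{Phi}.

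\begin{lemma}\label{lem:zero}
There is a constant $\kappa(d)\geq 1$ with the following property. Let $\Sigma\subseteq(\C^*)^d$ be a finite set containing $(1,\ldots,1)$, and let $D\ge1$. Suppose that a nonzero polynomial in $d$ variables of total degree at most $D$ vanishes on $\Sigma(d)$. Then there is a connected algebraic subgroup $H\ne(\C^*)^d$ such that $\Sigma$ meets at most $\kappa(d)D^{d-\dim H}$ cosets of $H$.
\end{lemma}

Embed $F$ in $\C$. Every proper algebraic subgroup $H$ of $(\C^*)^d$ lies in the kernel of a nontrivial monomial $X_1^{a_1}\cdots X_d^{a_d}$ with $a_j\in\Z$. Since the $\alpha_{i,j}$ are multiplicatively independent, such a monomial is injective on $\Gamma$. So distinct elements of $\Gamma$ lie in distinct cosets of $H$.

\subsection{Interpolation determinant}
Put
$$
D=\left\lceil(2\,d!\,y)^{1/d}\right\rceil\qquad\text{and}\qquad M=\binom{D+d}{d}\ge\frac{D^d}{d!}\ge2y,
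$$
and let $L$ be the least positive integer with $L^r>\kappa(d)D^d$. Then
\begin{equation}\label{eq:DL}
D\ll y^{1/d}\qquad\text{and}\qquad L\ll y^{1/r}.
\end{equation}
Let $\Sigma$ consist of the $L^r$ products of powers of the generators of $\Gamma$ with exponents in $\{0,\ldots,L-1\}$. By Lemma~\ref{lem:zero}, no nonzero polynomial of total degree at most $D$ vanishes on $\Sigma(d)$. In other words, the $M$ monomials $\mu_1,\ldots,\mu_M$ of total degree at most $D$ are linearly independent as functions on $\Sigma(d)$. We can therefore find $P_1,\ldots,P_M\in\Sigma(d)$ with
$$
\Delta=\det\bigl(\mu_a(P_b)\bigr)_{a,b=1}^M\ne0.
$$

Each entry is an algebraic integer whose conjugates have absolute value at most $\exp(O(DL))$. Since $\log M\ll D$, we obtain
\begin{equation}\label{eq:Delta}
\log\#(\cO_F/\Delta\cO_F)\ll\log M!+MDL\ll MDL.
\end{equation}

Now suppose that $\#\Gamma_\fp\le y$. Then the points $P_b$ fall into $t\le M/2$ classes modulo $\fp$. Choose one point in each class and subtract its column from the columns of the other points of that class. This gives $M-t$ columns with all entries in $\fp$, so $\Delta\in\fp^{M-t}$. Hence, by~\eqref{eq:Delta},
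$$
\frac M2\sum_{\fp:\ \#\Gamma_\fp\le y}\log\#(\cO_F/\fp)\ll MDL,
$$
and the theorem follows from~\eqref{eq:DL}.

\subsection{Subgroups of large index}
We apply Theorem~\ref{thm:orders} in the following form.

\begin{cor}\label{cor:index}
Let $1\le d\le n$, $0<\eta<1$ and $r\ge2n^2/\eta$, and let $\Gamma$ be as in Theorem~\ref{thm:orders}. Then only $O(x^{1-\eta/(2n)})$ rational primes lie below a prime ideal $\fp$ with $\#\Gamma_\fp\le4x^{d-\eta}$.
\end{cor}

\begin{proof}
We have $(d-\eta)(1/d+1/r)\le1-\eta/d+d/r\le1-\eta/(2n)$.
\end{proof}

\section{Construction and properties of the sifted sets of primes}\label{sec:sets}

\subsection{Parameters}
We fix $n$ and put
$$
w=3(n!)^2,\qquad W=\prod_{\ell\le w}\ell,\qquad h=n!\,W^{n+1},\qquad q_0=\max\{w,\,3\,n!\,W^n\}.
$$
We also fix a positive integer $m\le n!$. For a prime power $Q$, let $\rho(Q)$ be the proportion of $a\in(\Z/Q\Z)^*$ with $a^m=1$. In particular,
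\begin{equation}\label{eq:rho}
\rho(\ell)=\frac{\gcd(m,\ell-1)}{\ell-1}\le\frac1{2\,n!+1}\qquad\text{for }\ell>w.
\end{equation}

\subsection{Conditions in cyclotomic fields}
The first lemma allows us to control $p^m-1$ modulo primes which may be ramified in our fields.

\begin{lemma}\label{lem:cyc}
Let $F/\Q$ be a finite Galois extension and $\sigma\in\Gal(F/\Q)$. Let $B=Q_1\cdots Q_s$ be a product of powers of distinct primes. Suppose that
$$
[F\cap\Q(\zeta_B):\Q]\le t\qquad\text{and}\qquad\rho(Q_j)\le\frac1{2t+1},\quad j=1,\ldots,s.
$$
Among the extensions of $\sigma$ to $F(\zeta_B)$, consider those which send $\zeta_B$ to $\zeta_B^a$ with $a^m\not\equiv1\pmod{Q_j}$ for all $j$. Their proportion is at least $\frac12\prod_{j=1}^s(1-\rho(Q_j))$.
\end{lemma}

\begin{proof}
As the extension varies, $a$ runs once through a coset $a_0U$ of a subgroup $U\subseteq(\Z/B\Z)^*$ of index at most $t$. By orthogonality, the proportion equals
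$$
\sum_\chi\overline\chi(a_0)\prod_{j=1}^sS_j(\chi_j),\qquad\text{where}\quad S_j(\chi_j)=\frac1{\varphi(Q_j)}\sum_{\substack{a\in(\Z/Q_j\Z)^*\\a^m\ne1}}\chi_j(a).
$$
Here $\chi=\chi_1\cdots\chi_s$ runs through the characters trivial on $U$, and $\chi_j$ is the component of $\chi$ modulo $Q_j$. If $\chi_j$ is principal, then $S_j(\chi_j)=1-\rho(Q_j)$. Otherwise
$$
|S_j(\chi_j)|\le\rho(Q_j)\le\frac{1-\rho(Q_j)}{2t}.
$$
There are fewer than $t$ nonprincipal characters $\chi$, so together they contribute at most half as much as the principal one.
\end{proof}

\subsection{Sieving}
We use the Bombieri--Vinogradov theorem for Chebotarev classes due to Murty and Murty~\cite{MM}; see also~\cite{MP}. If the class meets an abelian subgroup of index at most $h$, where $h\ge4$, their theorem allows any exponent of distribution below $1/(h-2)$. The following weaker form is enough.

\begin{lemma}\label{lem:BV}
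Let $F/\Q$ be a finite Galois extension with group $G$, and let $\cC$ be a conjugacy class which meets an abelian subgroup of index at most $h$. Let $\pi_\cC(x;k,a)$ count the primes $p\le x$ with Frobenius class $\cC$ and $p\equiv a\pmod k$. Then for every fixed $A>0$,
$$
\sum_{\substack{k\le x^{1/h}\\ \gcd(k,\disc F)=1}}\ \max_{\gcd(a,k)=1}\left|\pi_\cC(x;k,a)-\frac{\#\cC}{\#G}\,\frac{\li x}{\varphi(k)}\right|\ll\frac x{(\log x)^A}.
$$
\end{lemma}

\begin{lemma}\label{lem:sieve}
There is $\eta\in(0,1)$, depending only on $n$, with the following property. Let $B$ be a squarefree integer coprime to $W$, and let $F/\Q$ be a finite Galois extension unramified at all primes not dividing $WB$. Assume that every element of $G=\Gal(F/\Q)$ lies in an abelian subgroup of index at most $h$. Let $\cD\subseteq G$ be a nonempty union of conjugacy classes, and put
$$
X=\frac{\#\cD}{\#G}\,\li x\prod_{\ell<x^\eta,\ \ell\nmid WB}(1-\rho(\ell)).
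$$
Consider the primes $p\le x$, $p\nmid WB$, with Frobenius class in $\cD$ such that $p^m-1$ has no prime factor $\ell<x^\eta$ with $\ell\nmid WB$. For all sufficiently large $x$, their number lies between $X/2$ and $2X$.
\end{lemma}

\begin{proof}
We sieve the numbers $p^m-1$, where $p\le x$, $p\nmid WB$ and the Frobenius class of $p$ lies in $\cD$, by the primes $\ell\nmid WB$. Let $k$ be squarefree and coprime to $WB$. The condition $k\mid p^m-1$ confines $p$ to $\varphi(k)\prod_{\ell\mid k}\rho(\ell)\le m^{\omega(k)}$ reduced classes modulo $k$, where $\omega(k)$ is the number of prime factors of $k$. We write the number of terms divisible by $k$ as
$$
\frac{\#\cD}{\#G}\,\li x\prod_{\ell\mid k}\rho(\ell)+r_k.
$$
By Lemma~\ref{lem:BV}, the trivial bound $O(x/\varphi(k))$ for each summand there, and the Cauchy inequality, we have
\begin{equation}\label{eq:rem}
\sum_{k\le x^{1/h}}|r_k|\ll\frac x{(\log x)^{m+2}},
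\end{equation}
the sum being over $k$ as above.

By~\eqref{eq:rho} and the theorem of Mertens, for $2\le u<z$ we have
$$
\prod_{u\le\ell<z,\ \ell\nmid WB}(1-\rho(\ell))^{-1}\le C\left(\frac{\log z}{\log u}\right)^{n!},
$$
with $C$ depending only on $n$. The fundamental lemma of the sieve~\cite[Lemma~6.3]{IK} therefore provides $s>1$, depending only on $n$, such that sieving up to $z=x^\eta$ with $\eta=1/(hs)$ leaves between $2X/3$ and $4X/3$ terms, up to an error bounded by the sum in~\eqref{eq:rem}. Since $X\gg x/(\log x)^{m+1}$, this error is $o(X)$.
\end{proof}

From now on $\eta$ is as in Lemma~\ref{lem:sieve}. We define
$$
\cU(x)=\{w<p\le x:\ \ell\nmid p^m-1\text{ for all }\ell\text{ with }w<\ell<x^\eta\}
$$
and
$$
Z(x)=\li x\prod_{w<\ell<x^\eta}(1-\rho(\ell)).
$$
The identity $\gcd(m,\ell-1)=\sum_{e\mid\gcd(m,\ell-1)}\varphi(e)$ and the theorem of Mertens for arithmetic progressions give
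\begin{equation}\label{eq:Z}
Z(x)\asymp\frac x{(\log x)^{\tau(m)+1}}.
\end{equation}
Lemma~\ref{lem:sieve} with $F=\Q$ and $B=1$ shows that, for large $x$,
\begin{equation}\label{eq:U}
\#\cU(x)\le2Z(x).
\end{equation}

\subsection{Subsets of $\cU(x)$ attached to algebraic integers}
We now find subsets of $\cU(x)$ whose relative size is bounded below in terms of $n$ alone. We first record how a witness is used.

\begin{lemma}\label{lem:witness}
Let $q$ be a witness for $\alpha$, and let $E$ be the splitting field of $\alpha$. Then $q$ is unramified in $E$. For each conjugate of $\alpha$, there is a prime of $E$ above $q$ at which this conjugate has valuation $1$ and all the others have valuation $0$.
\end{lemma}

\begin{proof}
The field $E$ is a compositum of fields in which $q$ is unramified. At any prime of $E$ above $q$, the valuations of the conjugates are non-negative integers with sum $1$. It remains to use that $\Gal(E/\Q)$ permutes the conjugates transitively.
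\end{proof}

\begin{lemma}\label{lem:P}
Let $\alpha$ be an algebraic integer of degree $n$ with minimal polynomial $f$, splitting field $E$ and a witness $q>q_0$. Let $\cC$ be a conjugacy class of $\Gal(E/\Q)$. Put $c_1=1/(8\,n!\,W^n)$. For all sufficiently large $x$, the set $\cU(x)$ contains at least $c_1Z(x)$ primes $p\nmid f(0)\disc f$ with Frobenius class $\cC$ and the following property:
\begin{itemize}
\item[$(*)$] if a root of $f$ modulo $p$ has degree $d$ over $\F_p$, then it is not an $\ell$th power in $\F_{p^d}$ for any prime $\ell\le w$ dividing $p^d-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_n$ be the roots of $f$, and choose $\beta_j$ with $\beta_j^W=\alpha_j$. Let $B$ be the product of the primes $\ell>w$ dividing $f(0)\disc f$, and write $B=qB_1$. The fields
$$
F_1=E(\zeta_{WB_1}),\qquad F_2=F_1(\beta_1,\ldots,\beta_n),\qquad F=F_2(\zeta_q)
$$
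are Galois over $\Q$ and unramified at the primes not dividing $WB$. Fix $\sigma\in\cC$, which we also regard as a permutation of $\{1,\ldots,n\}$. We extend $\sigma$ to $F$ in three steps.

\emph{Step 1.} We extend $\sigma$ to $F_1$ so that its $m$th power moves $\zeta_\ell$ for every $\ell\mid B_1$. By~\eqref{eq:rho}, Lemma~\ref{lem:cyc} applies to $E(\zeta_{B_1})$ with $t=n!$, and the further extension to $F_1$ is arbitrary. So at least a proportion $\frac12\prod_{\ell\mid B_1}(1-\rho(\ell))$ of the extensions qualify.

\emph{Step 2.} The prime $q$ is unramified in $F_1$. By Lemma~\ref{lem:witness}, the product $\alpha_1^{a_1}\cdots\alpha_n^{a_n}$ is a $W$th power in $F_1$ only if $W$ divides every $a_j$. Kummer theory gives $[F_2:F_1]=W^n$. An extension to $F_2$ of the automorphism from Step~1 is determined by the $W$th roots of unity $\xi_1,\ldots,\xi_n$ with
$$
\beta_j\longmapsto\xi_j\beta_{\sigma(j)},
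$$
and so all $W^n$ choices occur. In each cycle of $\sigma$, we take $\xi_j=\zeta_W$ for the last index and $\xi_j=1$ for the others. This selects a proportion $W^{-n}$ of the extensions.

\emph{Step 3.} We extend to $F$ so that the $m$th power moves $\zeta_q$. The field $F_2\cap\Q(\zeta_q)$ is totally ramified at $q$, while the ramification index of $q$ in $F_2$ is at most $W^n$. Hence this field has degree at most $W^n$. As $q>q_0$, we have $\rho(q)\le1/(2W^n+1)$. By Lemma~\ref{lem:cyc}, at least a proportion $\frac12(1-\rho(q))$ of the extensions qualify.

Let $\cD\subseteq G=\Gal(F/\Q)$ be the set of conjugates of the automorphisms obtained in this way. Then
\begin{equation}\label{eq:D}
\frac{\#\cD}{\#G}\ge\frac1{4\,n!\,W^n}\prod_{\ell\mid B}(1-\rho(\ell)).
\end{equation}

The field $F_0=E(\zeta_W,\beta_1,\ldots,\beta_n)$ is Galois over $\Q$ of degree at most $h$, and $F=F_0(\zeta_B)$. The preimage in $G$ of a cyclic subgroup $H$ of $\Gal(F_0/\Q)$ embeds in $H\times(\Z/B\Z)^*$. It is therefore abelian, and its index is at most $h$. So Lemma~\ref{lem:sieve} applies. Together with~\eqref{eq:D}, it produces at least $c_1Z(x)$ primes $p$, once $x$ is large.

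Let $p$ be one of these primes. Its Frobenius class in $E$ is $\cC$, and $p\nmid f(0)\disc f$ because $p\nmid WB$. By Steps~1 and~3, no prime factor of $B$ divides $p^m-1$. Hence $p\in\cU(x)$.

To verify $(*)$, choose a prime $\fp$ of $F$ above $p$ whose Frobenius element $\theta$ is one of the automorphisms constructed above. The roots $\alpha_j$ are distinct modulo $\fp$. So those in a cycle of $\sigma$ of length $d$ reduce to a full set of conjugates of degree $d$ over $\F_p$, and it suffices to consider the first index $j$ of the cycle. By Step~2 we have $\theta^d(\beta_j)=\zeta_W\beta_j$, that is,
$$
\beta_j^{p^d-1}\equiv\zeta_W\pmod\fp.
$$
If $\ell\le w$ divides $p^d-1$, then $\alpha_j^{(p^d-1)/\ell}\equiv\zeta_W^{W/\ell}\not\equiv1\pmod\fp$, which proves $(*)$.
\end{proof}

For units we need only a bound on the small prime factors of $p^n-1$.

\begin{lemma}\label{lem:P units}
Let $m=n$. There are $c_2>0$ and a positive integer $b$, depending only on $n$, with the following property. For every $S_n$-field $K$ and all sufficiently large $x$, the set $\cU(x)$ contains at least $c_2Z(x)$ primes $p$ which are inert in $K$ and satisfy $\ell^b\nmid p^n-1$ for all $\ell\le w$.
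\end{lemma}

\begin{proof}
Since $\rho(\ell^b)\le2n/\varphi(\ell^b)$, we can choose $b$ so that $\rho(\ell^b)\le1/(2\,n!+1)$ for all $\ell\le w$. Let $E$ be the Galois closure of $K$, let $\sigma$ be an $n$-cycle, and let $B$ be the product of the primes $\ell>w$ ramified in $E$. We apply Lemma~\ref{lem:cyc} to $E$ and $\sigma$, with the modulus $W^bB$ and $t=n!$. The conjugates of the resulting extensions form a subset of $\Gal(E(\zeta_{W^bB})/\Q)$ of density at least
$$
\frac1{2\,n!}\prod_{\ell\le w}(1-\rho(\ell^b))\prod_{\ell\mid B}(1-\rho(\ell)).
$$
In this group, the preimage of a cyclic subgroup of $\Gal(E/\Q)$ is abelian of index at most $n!$. The result now follows from Lemma~\ref{lem:sieve}, with $c_2=(4\,n!)^{-1}\prod_{\ell\le w}(1-\rho(\ell^b))$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:almost all}}

\subsection{Preliminary reductions}
Assume that no finite set $\cE_n$ has the required property. We can then choose, one after another, algebraic integers $\alpha_1,\alpha_2,\ldots$ of degree $n$ and classes $\cC_1,\cC_2,\ldots$ such that:
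\begin{itemize}
\item $\alpha_i$ has a witness $q_i>q_0$ which does not divide $\Nm\alpha_j$ for any $j<i$;
\item the inequality~\eqref{eq:artin} fails for $\alpha_i$ and $\cC_i$.
\end{itemize}
Passing to a subsequence, we may assume that the elements of all the $\cC_i$ have the same order $m\le n!$. We use Section~\ref{sec:sets} with this $m$, and put
$$
r=\lceil2n^2/\eta\rceil,\qquad T=n^2/\eta,\qquad R=\lfloor2rT/c_1\rfloor+1.
$$
We keep only $\alpha_1,\ldots,\alpha_R$. Let $f_i$ be the minimal polynomial of $\alpha_i$, and let $F$ be the splitting field of $f_1\cdots f_R$.

The $nR$ roots of $f_1,\ldots,f_R$ are multiplicatively independent. Indeed, suppose that there is a nontrivial relation, and let $i$ be the largest index for which a root of $f_i$ has a nonzero exponent. By Lemma~\ref{lem:witness}, some prime of $F$ above $q_i$ divides this root but no other root of $f_i$. It also divides no root of $f_j$ with $j<i$, because $q_i\nmid\Nm\alpha_j$. This is a contradiction.

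Let $\cP_i(x)\subseteq\cU(x)$ be the set of primes given by Lemma~\ref{lem:P} for $\alpha_i$ and $\cC_i$. We discard the finitely many primes dividing $\prod_jf_j(0)\disc f_j$. Let $\cB_i(x)$ be the set of the remaining $p\in\cP_i(x)$ modulo which some irreducible factor of $f_i$ is not primitive. The failure of~\eqref{eq:artin}, together with~\eqref{eq:Z}, means that $N_{\alpha_i,\cC_i}(x)=o(Z(x))$. Therefore
\begin{equation}\label{eq:B}
\#\cB_i(x)\ge(c_1+o(1))Z(x),\qquad i=1,\ldots,R.
\end{equation}

\subsection{Primes in many of the sets $\cB_i(x)$}
Let $p\in\cB_i(x)$. Then some root of $f_i$ modulo $p$, of degree $d$ say, is an $\ell$th power in $\F_{p^d}$ for a prime $\ell\mid p^d-1$. By $(*)$ we have $\ell>w$. Moreover, $d$ is the length of a cycle of an element of $\cC_i$, so $d\mid m$ and $\ell\mid p^m-1$. As $p\in\cU(x)$, it follows that $\ell\ge x^\eta$.

For a given $p\le x$ there are at most $T$ pairs $(d,\ell)$ with $d\le n$, $\ell\mid p^d-1$ and $\ell\ge x^\eta$. Suppose that $p$ lies in more than $rT$ of the sets $\cB_i(x)$. Then one pair $(d,\ell)$ serves for all $i$ in a set $I$ of $r$ indices.

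Fix a prime $\fp$ of $F$ above $p$, with Frobenius element $\theta\in\Gal(F/\Q)$. For $i\in I$, let $\gamma_i$ be a root of $f_i$ whose reduction $u_i$ modulo $\fp$ has degree $d$ and is an $\ell$th power in $\F_{p^d}$. Let $\Gamma\subseteq(F^*)^d$ be generated by the vectors
$$
\left(\gamma_i,\theta(\gamma_i),\ldots,\theta^{d-1}(\gamma_i)\right),\qquad i\in I.
$$
The coordinates of each vector are distinct roots of $f_i$, so all $dr$ coordinates are multiplicatively independent. Modulo $\fp$ these vectors become $(u_i,u_i^p,\ldots,u_i^{p^{d-1}})$. Projection to the first coordinate is thus injective on $\Gamma_\fp$, and its image consists of $\ell$th powers in $\F_{p^d}^*$. Hence
$$
\#\Gamma_\fp\le\frac{p^d-1}\ell\le x^{d-\eta}.
$$

The generators of $\Gamma$ are tuples of roots of $f_1\cdots f_R$. So $\Gamma$ belongs to a finite family of groups which does not depend on $p$ or $x$. Applying Corollary~\ref{cor:index} to each of them, we see that only $O(x^{1-\eta/(2n)})$ primes lie in more than $rT$ of the sets $\cB_i(x)$.

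\subsection{Double counting}
All the sets $\cB_i(x)$ are contained in $\cU(x)$. By~\eqref{eq:B}, \eqref{eq:U} and the bound just obtained,
$$
(Rc_1+o(1))Z(x)\le\sum_{i=1}^R\#\cB_i(x)\le2rTZ(x)+O\left(x^{1-\eta/(2n)}\right).
$$
The error term is $o(Z(x))$ by~\eqref{eq:Z}. Letting $x\to\infty$ we obtain $Rc_1\le2rT$, contrary to the choice of $R$. This proves Theorem~\ref{thm:main}.

\subsection{Almost all polynomials}
By a theorem of van der Waerden~\cite{vdW}, the monic polynomials of degree $n$ with Galois group $S_n$ have density $1$. This group contains an $n$-cycle. So, to prove Corollary~\ref{cor:almost all}, it suffices to show that the roots of almost all $f$ have a witness outside $\cE_n$.

A prime $q$ is a witness if $q\,\|\,f(0)$ and $q\nmid\disc f$. These conditions depend only on the coefficients of $f$ modulo $q^2$. The first has density $(q-1)/q^2$. Given the first, the second says that $f\equiv Xg\pmod q$ with $g$ squarefree and coprime to $X$ modulo $q$, which holds for a proportion $1+O(1/q)$ of the monic $g$ of degree $n-1$. By the Chinese Remainder Theorem, for every $Q$, the irreducible polynomials without a witness outside $\cE_n$ have upper density at most
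$$
\prod_{q\le Q,\ q\notin\cE_n}\left(1-\frac1q+O\left(\frac1{q^2}\right)\right).
$$
This product tends to $0$ as $Q\to\infty$.

\section{Proof of Theorem~\ref{thm:units} and Corollary~\ref{cor:class}}

\subsection{Preliminary reductions}
We use Section~\ref{sec:sets} with $m=n$, and take $c(n)=W^{-b}$ with $b$ as in Lemma~\ref{lem:P units}. Put
$$
r=\lceil2n^2/\eta\rceil,\qquad T=n/\eta,\qquad R=\lfloor2rT/c_2\rfloor+1.
$$
Assume that the conclusion fails for infinitely many $S_n$-fields. A number field has only finitely many subfields. So we can choose such fields $K_1,\ldots,K_R$ whose Galois closures satisfy
\begin{equation}\label{eq:new field}
E_i\not\subseteq E_1\cdots E_{i-1}.
\end{equation}
Let $\varepsilon_i$ be a unit of $K_i$ of infinite order for which the conclusion fails. Let $\varepsilon_{i,1},\ldots,\varepsilon_{i,n}$ be its images under the $n$ embeddings of $K_i$ in $F=E_1\cdots E_R$.

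We claim that, after removing any one conjugate for each $i$, the remaining $(n-1)R$ numbers are multiplicatively independent. Suppose that there is a nontrivial relation, and let $i$ be the largest index involved. Then
$$
\gamma=\prod_{j=1}^n\varepsilon_{i,j}^{a_j}\in E_1\cdots E_{i-1},
$$
where some but not all of the $a_j$ vanish. By~\eqref{eq:new field}, $\gamma$ is fixed by a nontrivial normal subgroup $H$ of $\Gal(E_i/\Q)=S_n$, and such a subgroup is transitive. Multiplying the $H$-conjugates of $\gamma$, we see that $\gamma^{\#H}$ is a power of $\prod_j\varepsilon_{i,j}=\pm1$. So $\gamma$ is a root of unity.

The vectors $(a_1,\ldots,a_n)\in\Z^n$ for which $\prod_j\varepsilon_{i,j}^{a_j}$ is a root of unity span an $S_n$-invariant subspace of $\Q^n$. This subspace contains $(1,\ldots,1)$, and it is proper since $\varepsilon_i$ has infinite order. As the standard representation of $S_n$ is irreducible, it is the line through $(1,\ldots,1)$. Hence all the $a_j$ are equal, a contradiction which proves the claim.

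\subsection{Double counting}
Let $\cB_i(x)\subseteq\cU(x)$ be the set given by Lemma~\ref{lem:P units} for $K_i$. We remove from it the finitely many primes which are ramified in $F$ or modulo which $\varepsilon_i$ has order at least $c(n)p^{n-1}$. Then $\#\cB_i(x)\ge(c_2+o(1))Z(x)$.

Let $\mathcal T_p$ be the cyclic group of elements of $\F_{p^n}^*$ of norm $\pm1$, so that
$$
p^{n-1}\le\#\mathcal T_p\le4p^{n-1}.
$$
For $p\in\cB_i(x)$, the reduction of $\varepsilon_i$ generates a subgroup of $\mathcal T_p$ of index greater than $W^b$. This index divides $p^n-1$, and $\ell^b\nmid p^n-1$ for $\ell\le w$. So the index has a prime factor $\ell>w$. Since $p\in\cU(x)$, we have $\ell\ge x^\eta$, and there are at most $T$ possibilities for $\ell$.

Suppose that $p$ lies in more than $rT$ of the sets $\cB_i(x)$. Then one $\ell$ serves for a set $I$ of $r$ indices. Fix a prime $\fp$ of $F$ above $p$, with Frobenius element $\theta$. For $i\in I$, the prime $p$ is inert in $K_i$, so $\theta$ permutes $\varepsilon_{i,1},\ldots,\varepsilon_{i,n}$ cyclically. Let $\Gamma\subseteq(F^*)^{n-1}$ be generated by
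$$
\left(\varepsilon_i,\theta(\varepsilon_i),\ldots,\theta^{n-2}(\varepsilon_i)\right),\qquad i\in I.
$$
By the claim, the coordinates of these vectors are multiplicatively independent. Projection to the first coordinate embeds $\Gamma_\fp$ in the subgroup of index $\ell$ of $\mathcal T_p$. Therefore $\#\Gamma_\fp\le4x^{n-1-\eta}$.

There are finitely many possibilities for $\Gamma$. By Corollary~\ref{cor:index} with $d=n-1$, the number of such primes $p$ is $o(Z(x))$. Hence, by~\eqref{eq:U},
$$
(Rc_2+o(1))Z(x)\le\sum_{i=1}^R\#\cB_i(x)\le(2rT+o(1))Z(x).
$$
This contradicts the choice of $R$ and proves Theorem~\ref{thm:units}.

\subsection{Picard groups}
Let $p$ be inert in $K$. By~\cite[Chapter~I, \S12]{Neu}, the order of the Picard group of $\Z+p\cO_K$ is $h_K$ times the index of the image of $\cO_K^*$ in $\F_{p^n}^*/\F_p^*$. For $n\ge3$ the field $K$ has a unit $\varepsilon$ of infinite order, and we take $p$ as in Theorem~\ref{thm:units}.

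An element $u\in\F_p^*$ of norm $\pm1$ from $\F_{p^n}$ satisfies $u^{2n}=1$. Hence the image of $\varepsilon$ in $\F_{p^n}^*/\F_p^*$ has order at least $c(n)p^{n-1}/(2n)$. This group has at most $2p^{n-1}$ elements, and Corollary~\ref{cor:class} follows.

\section{Comments}

As with the results of~\cite{GM,HB1}, our argument does not identify the exceptions. In particular, it does not decide the question for any one prescribed polynomial of degree $n\ge3$.

For algebraic integers of norm $\pm q$, the number of exceptional primes $q$ can be bounded explicitly. Distinct primes automatically satisfy the non-divisibility condition in the proof of Theorem~\ref{thm:main}, and there are at most $n!$ values of $m$. So at most $q_0+n!\,R$ primes are exceptional. This bound is very large, and for $n\le2$ the numerical results of the works cited in the introduction are much better.

It remains open to obtain an asymptotic formula for $N_{\alpha,\cC}(x)$ when $\cC$ consists of $n$-cycles and $n\ge3$, even under the GRH. Theorem~\ref{thm:orders} gives nothing in this direction, because its exponent $1/d+1/r$ exceeds $1$ when $r=1$.

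\end{document}
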